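\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{\textsc{Theorem}}[section]
\newtheorem{lem}{\textsc{Lemma}}[section]
\newtheorem{prop}{\textsc{Proposition}}[section]
\newtheorem{coro}{\textsc{Corollary}}[section]
\theoremstyle{definition}
\newtheorem{defi}{\textsc{Definition}}[section]
\theoremstyle{remark}
\newtheorem{rmq}{\textsf{Remark}}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\pf}[1]{\noindent\textbf{Proof of #1.}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\ub}{\overline u}
\newcommand{\yb}{\overline y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

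\title{Global exact controllability of the Fokker-Planck equation\\ with one localized control for all initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Fokker-Planck equation with no-flux boundary conditions on a smooth bounded domain of $\R^d$, $d\geqslant2$, when the drift can be modified only in an arbitrarily small open set. We prove that, in large time, a single potential supported in this set steers \emph{all} initial probability densities \emph{exactly} to a prescribed trajectory. The potential is smooth except at one point, which the underlying diffusion never reaches. More generally, we control the solution operator itself, and we deduce the simultaneous exact controllability of any number of linearly independent initial laws. Smooth potentials reach the same targets up to an arbitrarily small error, in a time independent of the error, and therefore produce arbitrarily large mixing rates. The proof uses moving traps to make an open-loop control act as a linear feedback with memory. We finally show that the waiting time, the restriction on the dimension and the singularity cannot be removed.
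\end{abstract}

\section{Introduction and main results}
\subsection{Introduction}

Throughout the article, $\Omega$ is a bounded connected open subset of $\R^d$ of class $C^\infty$, with outward unit normal $n$, and $\omega$ is a nonempty open subset of $\Omega$. For $T>0$, we write $Q_T:=(0,T)\times\Omega$ and $\Sigma_T:=(0,T)\times\partial\Omega$. We study the Fokker-Planck equation
\begin{equation}\label{FP}
\left\{\begin{array}{ll}
\partial_ty=\Delta y+\Div(uy)&\mbox{in }Q_T,\\
(\nabla y+uy)\cdot n=0&\mbox{on }\Sigma_T,\\
y(0,\cdot)=y^0,&
\end{array}\right.
\end{equation}
where $y^0$ is a probability measure and the drift $u$ may differ from a given drift $\ub$ only in $\omega$. The solution $y(t)$ is the law of the reflected diffusion (see \cite{LS})
\begin{equation}\label{SDE}
dX_t=-u(t,X_t)\,dt+\sqrt2\,dW_t-n(X_t)\,d\ell_t,\qquad X_0\sim y^0,
\end{equation}
where $W_t$ is a Brownian motion and $\ell_t$ is the local time on $\partial\Omega$.

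For controls acting on the whole domain, global controllability results can be found in \cite{Bla,Por,EKKB}, and related protocols are used in statistical physics \cite{GJPPT}. Scalar controls with a fixed spatial profile are treated in \cite{BKP,ACU}. Drifts localized in $\omega$ were considered by Duprez, Morancey and Rossi \cite{DMR} for the equation without diffusion. With diffusion, the closest work is that of Duprez and Lissy \cite{DL}. For Dirichlet boundary conditions, they prove local exact controllability to the trajectories, possibly with a reduced number of components. They leave aside mass-preserving boundary conditions, and their result does not cover data far from the trajectory.

In all these controllability results, the control is computed from $y^0$. But a law cannot be read off from one particle, and in mixing or sampling problems one wants a drift that works for every $y^0$. The object to be controlled is then the solution operator. Without diffusion, this leads to control problems on groups of diffeomorphisms \cite{AC}. With diffusion, strong flows acting on the whole domain can make the relaxation of all solutions arbitrarily fast \cite{CKRZ,FHPS}. Hess-Childs and Rowan \cite{HR} constructed a flow on the torus that dissipates all data in the limit of vanishing diffusivity, and Rowan \cite{Row} obtained superexponential decay of particular solutions at fixed diffusivity.

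A localized drift looks much weaker. With a probability bounded from below independently of the control, a particle starting outside $\overline\omega$ does not visit $\omega$ before time $T$. One could thus expect the Dirichlet eigenvalues of $\Omega\setminus\overline\omega$ to limit the mixing rate. We prove that, if $d\geqslant 2$, there is no such limit: \emph{a potential supported in $\omega$ and fixed in advance can give $X_T$ exactly the prescribed law, whatever the starting point}. To our knowledge, neither this statement nor its approximate version was known.

The mechanism is the following. A particle caught in a narrow well can be carried along with it, and for $d\geqslant2$ the other particles do not see the well. The well in which the particle sits records where and when it was caught. A family of wells can therefore measure $y$ in $\omega$ at early times and create, at later times, a source depending linearly on this measurement. Only nonnegative sources are produced in this way, whereas null controls change sign. The key point is to add the signed source to a capture and release procedure which has no effect at all on the final law. This step is close in spirit to the splitting of Markov chains \cite{Num}. The pattern ``observe first, act later'' is classical for sampled-data systems \cite{Kab}, and switched traps are used in experiments on stochastic resetting \cite{BBPMC}.

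The results are stated in Section \ref{s:main}. In Section \ref{s:lin}, we derive control and reconstruction operators from the null controllability of the heat equation. In Section \ref{s:op}, we construct the moving traps and use them to perturb the solution operator (Proposition \ref{key}). The main theorems are proved in Section \ref{s:traj}. Section \ref{s:neg} contains the negative results.

\subsection{Main results}\label{s:main}

We fix $\ub\in C^\infty([0,\infty)\times\Ob)^d$, bounded together with all its derivatives. We denote by $\mathcal M$ the space of finite signed measures on $\Ob$, by $\|\cdot\|$ the total variation norm (the $L^1$ norm for densities) and the associated operator norms, and by $\mathcal P$ the set of probability measures. The solution operator of \eqref{FP} from time $s$ to time $t$ is $P_u(t,s)$, and $P:=P_{\ub}$. A \emph{trajectory} is a function $\yb(t)=P(t,0)\yb^0$ with $\yb^0\in\mathcal P$.

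By backward uniqueness, a bounded drift cannot send two different data to the same state. We therefore allow one singular point.

\begin{defi}
Let $x_0\in\omega$. We denote by $\mathcal V_T(x_0)$ the set of potentials $V\in C^\infty([0,T]\times(\Ob\setminus\{x_0\}))$, vanishing for $x$ outside a compact subset of $\omega$, with the following property: for $u=\ub+\nabla V$, the solution of \eqref{SDE} started at any time $s<T$ from any $x\neq x_0$ almost surely stays at a positive distance from $x_0$ on $[s,T]$.
\end{defi}

For such a potential and $y^0(\{x_0\})=0$, equation \eqref{SDE} has a unique strong solution, and $y(t)=P_u(t,0)y^0$ is defined as its law. It has mass one and solves \eqref{FP} classically for $t>0$, $x\ne x_0$. It is the only nonnegative solution with these properties. Indeed, by the maximum principle, any other one dominates the solutions killed on $\partial B(x_0,r)$, which increase to $y$ as $r\to0$.

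\subsubsection{One control for all initial data}

\begin{theo}\label{th:exact}
Let $d\geqslant2$. There exists $T^*=T^*(\Omega,\omega,\ub)$ with the following property. For every $T\geqslant T^*$, every $x_0\in\omega$ and every trajectory $\yb$, there exists $V\in\mathcal V_T(x_0)$ such that the solution of \eqref{FP} with $u=\ub+\nabla V$ satisfies
\[
y(T)=\yb(T)\qquad\mbox{for every }y^0\in\mathcal P\mbox{ such that }y^0(\{x_0\})=0.
\]
\end{theo}

\begin{theo}\label{th:smooth}
Let $d\geqslant2$. For every $T\geqslant T^*$, every trajectory $\yb$ and every $\eps>0$, there exists $V\in C_c^\infty((0,T)\times\omega)$ such that, with $u=\ub+\nabla V$,
\[
\|y(T)-\yb(T)\|\leqslant\eps\qquad\mbox{for every }y^0\in\mathcal P.
\]
If $\ub$ does not depend on time, then for every $\Lambda>0$ there exists a smooth $T^*$-periodic potential supported in $\omega$ for which any two solutions with data in $\mathcal P$ satisfy
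\[
\|y_1(t)-y_2(t)\|\leqslant e^{-\Lambda(t-T^*)}\|y_1^0-y_2^0\|,\qquad t\geqslant0.
\]
\end{theo}

\begin{rmq}
\begin{itemize}
\item The control is open-loop, so that the controlled equation is linear and \eqref{SDE} is a Markov process. In Theorem \ref{th:exact}, all solutions with integrable data of zero mean vanish at time $T$.
\item If $\ub=\nabla U(x)$, one can take for $\yb$ the normalized density $e^{-U}$. Then $X_T$ is an exact sample of the Gibbs measure, at a deterministic time and from any starting point $x\neq x_0$.
\item The time $T^*$ depends neither on $\eps$ nor on $\Lambda$. Time-independent potentials cannot give arbitrary rates, and neither can incompressible flows supported in a small ball (Proposition \ref{neg2}).
\item We obtain no estimate on the size of $V$. We do not know the optimal value of $T^*$, nor whether time-independent drifts of general form can give arbitrary rates.
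\end{itemize}
\end{rmq}

\subsubsection{Controllability of the solution operator}

Theorem \ref{th:exact} is an instance of a more general fact. A localized potential can reproduce exactly the effect of any linear mass-preserving operation, performed on the whole of $\Omega$ at a time $t_0>0$.

\begin{theo}\label{th:op}
Let $d\geqslant2$, $x_0\in\omega$ and $0<t_0<T$. Let $K$ be a bounded linear operator on $L^1(\Omega)$ such that $\int_\Omega Kz=\int_\Omega z$ for all $z$. There exist $C=C(\Omega,\omega,\ub,t_0)$ and $\eta=\eta(\Omega,\omega,\ub,t_0,T)>0$ such that, if
\[
\mbox{\rm(i)}\quad T\geqslant C(1+\log\|K\|)\qquad\mbox{or}\qquad\mbox{\rm(ii)}\quad\|K-\mathrm{Id}\|\leqslant\eta,
\]
then there exists $V\in\mathcal V_T(x_0)$ such that, on measures which do not charge $x_0$,
\[
P_{\ub+\nabla V}(T,0)=P(T,t_0)\,K\,P(t_0,0).
\]
\end{theo}

In particular, one time $T$ suits all Markov operators $K$.

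\begin{coro}\label{cor}
Let $d\geqslant2$ and $x_0\in\omega$. Let $\yb_1,\dots,\yb_N$ be trajectories, and let $y_1^0,\dots,y_N^0\in\mathcal P$ give no mass to $x_0$. In each of the following cases, a single $V\in\mathcal V_T(x_0)$ gives $y_i(T)=\yb_i(T)$ for all $i$:
\begin{itemize}
\item[\rm(i)] the $y_i^0$ are linearly independent and $T$ is large enough, depending on the $y_i^0$;
\item[\rm(ii)] $T>0$ is arbitrary, the $\yb_i^0$ are linearly independent, and $\max_i\|y_i^0-\yb_i^0\|$ is small enough.
\end{itemize}
\end{coro}

For a single known datum, no singularity is needed. The following result is much simpler than the previous ones. It provides the no-flux and global counterparts of \cite[Theorem 1.1]{DL}.

\begin{theo}\label{th:one}
Let $d\geqslant1$. There exists $T_*=T_*(\Omega,\omega,\ub)$ such that, for every $T\geqslant T_*$, every trajectory $\yb$ and every $y^0\in\mathcal P$, some control $u=\ub+v$ with $v\in C_c^\infty((0,T)\times\omega)^d$ gives $y(T)=\yb(T)$. The same holds for any $T>0$ if $\|y^0-\yb^0\|$ is small enough.
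\end{theo}

\section{Null controllability of the linear system}\label{s:lin}

We first fix some notation. All balls $B$ are open and satisfy $\overline B\subset\Omega$. If $B$ has center $x_B$ and radius $3\rho$, we denote by $D\subset B'\subset B''$ the concentric balls of radii $\rho/2$, $\rho$ and $2\rho$. We write $L^1_0$ for the space of integrable functions of zero mean. For $\nu\in\mathcal P$, we set $\Pi_\nu\mu:=\mu(\Ob)\nu$.

We use the following classical facts (see for instance \cite{Ito}). If $u$ is smooth, $P_u(t,s)$ has a kernel $p_u(t,x;s,\sigma)$, continuous and positive for $s<t$ and $x,\sigma\in\Ob$. The diffusion killed when it leaves $B''$ has a solution operator $P^B_u$ and a kernel $p_u^B$. This kernel is continuous and positive for $s<t$ and $x,\sigma\in B''$, and depends only on the restriction of $u$ to $B''$. We omit the index when $u=\ub$. If $t-s$ stays in a compact subset of $(0,\infty)$, then $p$ on $\Ob\times\Ob$ and $p^B$ on $B'\times B'$ lie between two positive constants, uniformly in $s$. In particular, $p(s+1,x;s,\sigma)\geqslant c_1>0$, and Doeblin's argument gives $\vartheta\in(0,1)$ such that
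\begin{equation}\label{doeblin}
\|P(t,s)\mu\|\leqslant\vartheta^{\lfloor t-s\rfloor}\|\mu\|\qquad\mbox{if }\mu(\Ob)=0.
\end{equation}

The only controllability result that we borrow is the following version of the theorems of \cite{LR,FI}.

\begin{lem}[see \cite{FGGP}]\label{lem:null}
Let $O\subset\Omega$ be open and nonempty, $\tau>0$, $A\in L^\infty(Q_\tau)$, $F\in L^\infty(Q_\tau)^d$ and $\beta\in L^\infty(\Sigma_\tau)$. For every $z\in L^2(\Omega)$, there exists $f\in L^2((0,\tau)\times O)$ with $\|f\|_{L^2}\leqslant C\|z\|_{L^2}$ such that the solution of
\[
\partial_tw-\Delta w+F\cdot\nabla w+Aw=f\mathbf 1_O\ \mbox{ in }Q_\tau,\qquad\partial_nw+\beta w=0\ \mbox{ on }\Sigma_\tau,\qquad w(0)=z
\]
vanishes at time $\tau$. The constant $C$ depends only on $\Omega$, $O$, $\tau$ and a bound for $A$, $F$, $\beta$.
\end{lem}

\begin{lem}\label{lem:Hg}
Let $B$ be a ball, let $I=(a,b)\subset(0,\infty)$, and let $I_0$ be the closed middle third of $I$. There exists $C=C(\Omega,\ub,B,|I|)$ such that the following holds.
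\begin{itemize}
\item[\rm(i)] There is a linear map $H:\mathcal M\to C_c^\infty(I\times B')$ such that $Hz$ vanishes for $t\notin I_0$, $\|Hz\|_{L^\infty}\leqslant C\|z\|$, and
\[
P(b,a)z=\int_IP(b,t)\,Hz(t)\,dt.
\]
\item[\rm(ii)] There is a Lipschitz map $g:I\times B'\to L^2(\Omega)$, vanishing for $s\notin I_0$, such that $\|g(s,\sigma)\|_{L^2}\leqslant C$ and, for every $\mu\in\mathcal M$,
\[
P(b,a)\mu=\iint_{I\times B'}\big(P(s,a)\mu\big)(\sigma)\,g(s,\sigma)\,ds\,d\sigma.
\]
\end{itemize}
\end{lem}

\pf{Lemma \ref{lem:Hg}}
We regularize the controls by a cut-off argument, as in \cite{GP}. Write $I_0=[a_1,a_2]$, $L=\Delta+\Div(\ub\,\cdot)$ and $Y(t)=P(t,a)z$. We have $\|Y(t)\|_{L^2}\leqslant C\|z\|$ for $(a+a_1)/2\leqslant t\leqslant b$. Let $f$ be the control of minimal norm in $L^2(I_0\times D)$ that steers $Y(a_1)$ to $0$ at time $a_2$. It exists by Lemma \ref{lem:null} and depends linearly on $z$. Let $\widehat Y$ be the controlled solution, extended by $Y$ before $a_1$ and by $0$ after $a_2$.

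Take $\chi\in C_c^\infty(B')$ equal to $1$ near $\overline D$, and a smooth function $\theta(t)$ equal to $1$ for $t\leqslant a_1$ and to $0$ for $t\geqslant a_2$. The function
\begin{equation}\label{defw}
w:=(1-\chi)\widehat Y+\chi\theta Y
\end{equation}
equals $Y$ for $t\leqslant a_1$, vanishes for $t\geqslant a_2$, and satisfies
\[
(\partial_t-L)w=\chi\theta'Y+[L,\chi](\widehat Y-\theta Y)=:-Hz.
\]
The right-hand side is supported in $I_0\times\operatorname{supp}\chi$. The functions $Y$ and $\widehat Y$ solve the homogeneous equation in $I\times\Omega$ and $I\times(\Omega\setminus\overline D)$ respectively. By interior regularity, $w$ and $Hz$ are smooth in $I\times B'$ and bounded by $C\|z\|$ in $C^1(I_0\times B')$. Duhamel's formula gives (i).

After reversing time, the same construction applies to the adjoint equation $-\partial_t\psi=\Delta\psi-\ub\cdot\nabla\psi$, $\partial_n\psi=0$. It gives a linear map $G:L^2(\Omega)\to C_c^\infty(I\times B')$ with $\|G\varphi\|_{C^1}\leqslant C\|\varphi\|_{L^2}$ and
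\[
P(b,a)^*\varphi=\int_IP(s,a)^*G\varphi(s)\,ds.
\]
Define $g$ by $G\varphi(s,\sigma)=\langle g(s,\sigma),\varphi\rangle_{L^2}$. Integrating the last identity against $\mu$ gives (ii).
\cqfd

\pf{Theorem \ref{th:one}}
Take a ball $B\subset\omega$. For large $T$, let $I=(T-1,T)$ and $z=P(T-1,0)(y^0-\yb^0)$. By \eqref{doeblin}, $\|z\|$ is small, uniformly in the data. For the local statement, let $I=(0,T)$ and $z=y^0-\yb^0$.

Let $w$ be given by \eqref{defw} and set $m(t)=\int_\Omega w(t)$. Since $z$ has zero mass, $m$ vanishes outside $I_0$, and $m'=-\int_\Omega Hz$. Take $\chi_0\in C_c^\infty(B')$ of integral $1$ and set $\widetilde w=w-m\chi_0$. Then $(\partial_t-L)\widetilde w$ belongs to $C_c^\infty(I\times B')$, vanishes for $t\notin I_0$ and has zero mean at each time. Hence it equals $\Div F$ for some $F\in C_c^\infty(I\times B')^d$ vanishing for $t\notin I_0$. On $I_0\times B'$, we have $\yb\geqslant c>0$ and $|\widetilde w|\leqslant C\|z\|\leqslant c/2$. The control $v=F/(\yb+\widetilde w)$, extended by zero, produces the solution $y=\yb+\widetilde w$ on $I$, and $\widetilde w(T)=0$.
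\cqfd

\section{Approximate control of the solution operator}\label{s:op}

In this section and the next one, $d\geqslant2$.

\subsection{Moving traps}

We need the fact that curves are polar, with a bound which does not involve the drift far from the curve.

\begin{lem}\label{lem:polar}
Let $A,R,\tau,\eps>0$. There exists $r\in(0,R)$ with the following property. Let $\gamma$ be a smooth path on an interval $[s,s']$ of length at most $\tau$, with $|\gamma'|\leqslant A$ and $B(\gamma(t),R)\subset\Omega$. Let $u$ be a smooth drift with $|u(t,x)|\leqslant A$ for $|x-\gamma(t)|<R$. If $|X_s-\gamma(s)|\geqslant R$, then
\[
\mathbb P\big(|X_t-\gamma(t)|\leqslant r\mbox{ for some }t\in[s,s']\big)\leqslant\eps.
\]
\end{lem}

\pf{Lemma \ref{lem:polar}}
We may assume $R\leqslant1/e$. Let $f(x)=\chi(x)\log\log(1/|x|)$, where $\chi\in C_c^\infty(B(0,R))$ is nonnegative and equals $1$ on $B(0,R/2)$. For $0<|x|<R/2$, we have $|\nabla f|=(|x|\log(1/|x|))^{-1}$ and, since $d\geqslant 2$, $\Delta f\leqslant-|\nabla f|^2$. Hence $\Delta f+2A|\nabla f|\leqslant C(A,R)$ on $\R^d\setminus\{0\}$. For $r<R/2$, It\^o's formula applied to $f(X_t-\gamma(t))$ bounds the probability by $C(A,R)\tau/\log\log(1/r)$.
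\cqfd

We now describe an idealized way of acting on the particle.

\begin{defi}
Let $u$ be a smooth drift. A \emph{transfer scheme} in $(a,b)\times B$ consists of times $a<s_1<\dots<s_N<b'<b$ and, for each $k$, of a measurable family $(\pi_k(\sigma))_{\sigma\in B}$ of nonnegative measures of mass at most $1$ on $(s_k,b')\times B$, which give no mass to the sets $\{t=s_l\}$.

The particle follows \eqref{SDE}. If it is present at $\sigma\in B$ at time $s_k$, then with probability $\pi_k(\sigma;dt\,dx)$ it is removed and reappears at time $t$ at the point $x$, from which it follows the same rules. With the remaining probability, nothing happens. The \emph{operator of the scheme} maps the law at time $a$ to the law at time $b$.
\end{defi}

\begin{prop}\label{traps}
Let $Q$ be the operator of a transfer scheme in $(a,b)\times B$. For every $\eps>0$, there exists $V\in C_c^\infty((a,b)\times B)$ such that $\|P_{u+\nabla V}(b,a)-Q\|\leqslant\eps$.
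\end{prop}

\pf{Proposition \ref{traps}}
We first reduce the problem to a weak convergence statement, then to a scheme made of finitely many deterministic transfers. Each transfer is then performed by one trap.

\step{1: weak convergence is enough.}
Fix $a'\in(a,s_1)$. All the operators considered below have the form $P_u(b,b')MP_u(a',a)$, where $M$ is a Markov operator. Suppose that $M_n^*\varphi\to M^*\varphi$ pointwise for every $\varphi\in C(\Ob)$. The convergence then holds in $L^1(\Omega)$, uniformly for $\varphi$ in the compact set $\{p_u(b,x;b',\cdot):x\in\Ob\}$ of $C(\Ob)$. Since $p_u(a',\cdot\,;a,\cdot)$ is bounded, the kernels of $P_u(b,b')M_nP_u(a',a)$ converge uniformly. Hence these operators converge in norm.

We therefore fix $\varphi\in C(\Ob)$, and we set $s_0=a'$ and $s_{N+1}=b'$. Let $\psi(t,x)$ be the expected value of $\varphi$ at time $b'$ for a particle present at $(t,x)$, just after the possible removal if $t=s_k$. Then $\psi(t)=P_u(s_{k+1},t)^*\psi_{k+1}$ for $s_k\leqslant t<s_{k+1}$, where $\psi_{N+1}=\varphi$ and
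\begin{equation}\label{rec}
\psi_k(\sigma)=\psi(s_k,\sigma)+\mathbf 1_B(\sigma)\int\big(\psi(t,x)-\psi(s_k,\sigma)\big)\,\pi_k(\sigma;dt\,dx).
\end{equation}
The function $\psi$ is bounded by $\|\varphi\|_{L^\infty}$ and continuous on each slab $S_k=[s_k,s_{k+1})\times\Ob$.

\step{2: reduction to elementary schemes.}
Let $\Gamma_k=d\sigma\,\pi_k(\sigma;dt\,dx)$. Consider a sequence of schemes with the same times such that $\Gamma_k^n\to\Gamma_k$ weakly for all $k$. We claim that $\psi^n\to\psi$ locally uniformly on each slab. This is clear on $S_N$. Suppose that it holds on $S_k,\dots,S_N$. Since $\Gamma_k$ gives no mass to the times $s_k,\dots,s_{N+1}$, we can pass to the limit in \eqref{rec} integrated against a continuous function of $\sigma$. Thus $\psi^n_k\to\psi_k$ weakly-$*$ in $L^\infty(\Omega)$, and the continuity of $p_u$ gives the claim on $S_{k-1}$. By Step 1, the operators of these schemes converge to $Q$.

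We call a scheme \emph{elementary} if it is given by finitely many times $\tau_j\in\{s_1,\dots,s_N\}$, closed balls $D_j\subset B$ and points $(t_j,x_j)$, as follows: balls with the same $\tau_j$ are disjoint, a particle present in $D_j$ at time $\tau_j$ is sent to $(t_j,x_j)$, and there is no other removal.

Every scheme is a limit of elementary ones in the above sense. Indeed, partition $B$, up to a null set, into finitely many open sets $O$ of diameter at most $1/n$. Partition $((s_k,b')\setminus\{s_1,\dots,s_N\})\times B$ into finitely many Borel sets $F$ of diameter at most $1/n$. Since $\sum_F\Gamma_k(O\times F)\leqslant|O|$, we can cut out of $O$, by parallel hyperplanes, disjoint open sets $O_F$ of volume $\Gamma_k(O\times F)$. By Vitali's covering theorem, finitely many disjoint closed balls fill $O_F$ up to a proportion $1/n$. We send these balls to one point of $F$. The resulting measures converge weakly to $\Gamma_k$.

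We may thus assume that the scheme is elementary. Choose smooth paths $\gamma_j:[\tau_j,t_j]\to B$ from the center of $D_j$ to $x_j$, such that $\gamma_j(\tau_i)\notin D_i$ whenever $\tau_j<\tau_i<t_j$. This is possible because finitely many closed balls contained in $B$ do not cover $B$. Since $d\geqslant2$, the range of $\gamma_i-\gamma_j$ is a null set. Translating the triples $(D_j,\gamma_j,x_j)$ one after the other by arbitrarily small vectors, which changes the $\Gamma_k$ arbitrarily little, we may therefore assume that the compact sets
\begin{equation}\label{skeleton}
(\{\tau_j\}\times D_j)\cup\{(t,\gamma_j(t)):\tau_j\leqslant t\leqslant t_j\}
\end{equation}
are pairwise disjoint.

\step{3: construction of the traps.}
For small $r>0$, let $\rho_j$ be a smooth nonincreasing function on $[\tau_j,t_j]$, equal to the radius of $D_j$ at $\tau_j$ and to $r$ on $[\tau_j+r,t_j]$. Set
\[
z_j(t,x)=\frac{|x-\gamma_j(t)|^2}{\rho_j(t)^2},\qquad\mathcal T_j=\{(t,x):\tau_j\leqslant t\leqslant t_j,\ z_j(t,x)\leqslant1\}.
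\]
As $r\to0$, the tubes $\mathcal T_j$ shrink to the sets \eqref{skeleton}. For small $r$, they are thus disjoint and contained in $(a',b')\times B$. Let $\Phi(z)=-e^{-1/(1-z)}$ for $z<1$ and $\Phi(z)=0$ for $z\geqslant 1$, so that $\Phi'>0$ on $[0,1)$. For $A>0$, define
\begin{equation}\label{defV}
V=A\sum_j\mathbf 1_{[\tau_j,t_j]}(t)\,\Phi(z_j).
\end{equation}
Let $\zeta=(z_j-1+r)_+$. On $\mathcal T_j\cap\{z_j\leqslant1-r/2\}$, we have
\[
\big(\partial_t+\Delta-(u+\nabla V)\cdot\nabla\big)\zeta^3\leqslant C\zeta-3A\zeta^2\Phi'(z_j)|\nabla z_j|^2\leqslant C\zeta-cA\zeta^2\leqslant\frac{C^2}{4cA},
\]
where $C,c>0$ depend on $r$ but not on $A$. By It\^o's formula, a particle with $z_j\leqslant1-r$ at time $\tau_j$ reaches the level $z_j=1-r/2$ before $t_j$ with probability at most $C(r)/A$. We choose $A=A(r)$ so that this is at most $r$. Then the diffusion $X$ with drift $u+\nabla V$ satisfies
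\begin{equation}\label{hold}
\mathbb P\big(|X_{t_j}-x_j|\leqslant r\ \big|\ X_{\tau_j}=\sigma\big)\geqslant1-r\qquad\mbox{if }z_j(\tau_j,\sigma)\leqslant1-r.
\end{equation}

\step{4: convergence.}
Let $\Psi^r(t)=P_{u+\nabla V}(b',t)^*\varphi$. Let $(t_*,x_*)$ be either one of the points $(t_i,x_i)$ or a point of $\{a'\}\times\Ob$. We prove by downward induction on $t_*$ that
\begin{equation}\label{conv}
\sup_{|x-x_*|\leqslant r}|\Psi^r(t_*,x)-\psi(t_*,x_*)|\longrightarrow0\qquad\mbox{as }r\to0.
\end{equation}
Let $X$ and $X^0$ be the diffusions with drifts $u+\nabla V$ and $u$, started from $(t_*,x)$ and driven by the same Brownian motion. The probability of each of the following events tends to $0$, uniformly for $|x-x_*|\leqslant r$:
\begin{itemize}
\item for some $j$ with $\tau_j>t_*$, the point $X^0_{\tau_j}$ lies within $r^{1/3}$ of $\partial D_j$;
\item for some $j$ with $\tau_j>t_*$, the process $X^0$ moves by more than $r^{1/3}/2$ during $[\tau_j,\tau_j+r]$;
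\item for some $j$ with $t_j>t_*$ and some $t\in[\max(t_*,\tau_j),t_j]$, one has $|X^0_t-\gamma_j(t)|\leqslant r$.
\end{itemize}
For the first event, we use that $X^0_{\tau_j}$ has a bounded density. For the second one, we use that displacements in time $r$ are of order $r^{1/2}$. For the third one, note that at time $\max(t_*,\tau_j)$ the distance from $X^0$ to $\gamma_j$ is at least $R$ with probability $1-O(R^d)$, for small $R$ and $r$. This follows from the density bound if $\tau_j>t_*$, and from the disjointness of the sets \eqref{skeleton} if $\tau_j<t_*$. We then apply Lemma \ref{lem:polar}, and let $r\to0$ and then $R\to0$.

Let $\mathsf j$ be the index with the smallest $\tau_j>t_*$ such that $X^0_{\tau_j}\in D_j$, and set $\mathsf j=\infty$ if there is none. Outside the three events and for small $r$, the process $X^0$ meets $\mathcal T_j$ after time $t_*$ only if $\tau_j>t_*$ and $X^0_{\tau_j}\in D_j$, and in this case $z_j(\tau_j,X^0_{\tau_j})\leqslant1-r$. Hence $X=X^0$ up to time $\tau_{\mathsf j}$, or up to time $b'$ if $\mathsf j=\infty$. The Markov property, \eqref{hold} and the induction hypothesis at the times $t_j>t_*$ give
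\[
\Psi^r(t_*,x)=\sum_j\mathbb P(\mathsf j=j)\,\psi(t_j,x_j)+\mathbb E\big[\varphi(X^0_{b'})\mathbf 1_{\mathsf j=\infty}\big]+o(1)=\psi(t_*,x)+o(1).
\]
Since $\psi(t_*,\cdot)$ is continuous, \eqref{conv} follows.

By \eqref{conv} for $t_*=a'$ and Step 1, $P_{u+\nabla V}(b,a)\to Q$ in norm. It remains to replace, for fixed $r$, the indicator functions in \eqref{defV} by functions of $C_c^\infty(\tau_j,t_j)$ which are close to them in $L^2$. By Girsanov's theorem, this changes the solution operator arbitrarily little in norm.
\cqfd

\subsection{An open-loop control acting as a feedback}

The next proposition is the core of the article. Its constant $\kappa$ depends neither on the distance between the intervals $I$ and $J$ nor on the drift between them.

\begin{prop}\label{key}
Let $B$ be a ball and let $I=(a,a_1)$ and $J=(b_1,b)$ be intervals of length at most $1$, with $0\leqslant a<a_1<b_1<b$. There exists $\kappa=\kappa(\Omega,\ub,B,|I|,|J|)>0$ with the following property. Let $u$ be a smooth drift on $[a,b]$, equal to $\ub$ for $t\in I\cup J$, and set
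\begin{equation}\label{defq}
q:=\inf\big\{p^B_u(t,x;s,\sigma):\ s\in I,\ t\in J,\ \sigma,x\in B'\big\}>0.
\end{equation}
If $E:L^1(\Omega)\to L^1_0$ is linear and $\|E\|\leqslant\kappa q$, then
\[
P(b,b_1)\big(P_u(b_1,a_1)+E\big)P(a_1,a)
\]
is a norm limit of operators $P_{u+\nabla V}(b,a)$ with $V\in C_c^\infty((a,b)\times B)$.
\end{prop}

\pf{Proposition \ref{key}}

\step{1: the signed feedback.}
Let $g$ be given by Lemma \ref{lem:Hg} on $I$, and $H$ by Lemma \ref{lem:Hg} on $J$. For $(s,\sigma)\in I\times B'$, set
\[
h(s,\sigma):=HEg(s,\sigma)\in C_c^\infty(J\times B').
\]
This function of $(t,x)$ vanishes for $t$ outside the middle third $J_0$ of $J$. It is bounded by $C\|E\|$ with $C=C(\Omega,\ub,B,|I|,|J|)$, and it is Lipschitz with respect to $(s,\sigma)$. We take $\kappa=1/(2C)$, so that $|h|\leqslant q/2$.

Write $\mathcal Rf=\int_JP(b,t)f(t)\,dt$. Then $\mathcal Rh(s,\sigma)=P(b,b_1)Eg(s,\sigma)$. Taking masses, we see that $h(s,\sigma)$ has zero integral over $J\times B'$. Moreover, for $\mu\in\mathcal P$ and $y(s)=P(s,a)\mu$,
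\begin{equation}\label{feedback}
\iint_{I\times B'}y(s,\sigma)\,\mathcal Rh(s,\sigma)\,ds\,d\sigma=P(b,b_1)EP(a_1,a)\mu.
\end{equation}

\step{2: a transfer with no effect.}
Let $X$ be the diffusion with drift $u$ started from $(s,\sigma)\in I\times B'$. Let $\xi$ be the minimum of its exit time from $B''$ and of an independent variable uniformly distributed on $J_0$. Denote by $\pi^0(s,\sigma)$ the law of $(\xi,X_\xi)$. It gives no mass to any fixed time, because $\mathbb P(X_t\in\partial B'')=0$. Since $|J_0|\leqslant1$,
\begin{equation}\label{minor}
\pi^0(s,\sigma;dt\,dx)\geqslant q\,dt\,dx\qquad\mbox{on }J_0\times B'.
\end{equation}
The strong Markov property gives
\begin{align}
\int P_u(b,t)\delta_x\ \pi^0(s,\sigma;dt\,dx)&=P_u(b,s)\delta_\sigma,\label{inv1}\\
\int_{\{t<s'\}}P(s',t)\delta_x\ \pi^0(s,\sigma;dt\,dx)&=P(s',s)\delta_\sigma-P^B(s',s)\delta_\sigma\qquad(s<s'<a_1).\label{inv2}
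\end{align}

\step{3: superposition.}
Let $N\geqslant1$, $\tau=|I|/(N+1)$ and $s_k=a+k\tau$ for $1\leqslant k\leqslant N$. For $\sigma\in B'$, define
\begin{equation}\label{defhk}
h_k(\sigma)=h(s_k,\sigma)+\tau\sum_{l>k}\int_{B'}p^B(s_l,\sigma';s_k,\sigma)\,h(s_l,\sigma')\,d\sigma'
\end{equation}
and
\[
\pi_k(\sigma)=\tau\big(\pi^0(s_k,\sigma)+h_k(\sigma)\,dt\,dx\big).
\]
Set $\pi_k(\sigma)=0$ for $\sigma\notin B'$. The function $h_k(\sigma)$ has zero integral and $|h_k(\sigma)|\leqslant q$. By \eqref{minor}, $\pi_k(\sigma)$ is a nonnegative measure of mass $\tau\leqslant1$ for $\sigma\in B'$. We have thus defined a transfer scheme in $(a,b)\times B$. Let $Q_N$ be its operator.

Start from $\mu\in\mathcal P$, and let $f_l$ be the density of the particles present just before $s_l$. At any time, the law of the present particles is the evolution of $\mu$, minus the evolution of what has been removed, plus the evolution of what has reappeared. The terms $h_k$ play no role before $b_1$, so that \eqref{inv2} gives
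\begin{equation}\label{fl}
f_l=y(s_l)-\tau\sum_{k<l}P^B(s_l,s_k)(\mathbf 1_{B'}f_k).
\end{equation}
At time $b$, by \eqref{inv1}, the removals cancel with the contribution of $\pi^0$. Hence
\[
Q_N\mu-P_u(b,a)\mu=\tau\sum_k\int_{B'}f_k(\sigma)\,\mathcal Rh_k(\sigma)\,d\sigma=\tau\sum_l\int_{B'}y(s_l,\sigma)\,\mathcal Rh(s_l,\sigma)\,d\sigma,
\]
where we have inserted \eqref{defhk}, exchanged the sums and used \eqref{fl}. The right-hand side is a Riemann sum for \eqref{feedback}. It converges as $N\to\infty$ uniformly in $\mu$, because $h(s,\sigma)=0$ for $s\notin I_0$ and the functions $y$ are uniformly bounded and equicontinuous on compact subsets of $I\times\Ob$. We conclude by Proposition \ref{traps}.
\cqfd

\section{Controllability to the trajectories}\label{s:traj}

\subsection{Smooth potentials}

We would like to apply Proposition \ref{key} with $E=\Pi_\nu-P_u(b_1,a_1)$. On a long interval, both $\|E\|$ and $q$ are exponentially small, and we need $\|E\|$ to be the smaller one. We obtain this by choosing a drift which keeps the particle in $B''$ without destroying the mixing.

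\begin{lem}\label{lem:well}
Let $B$ be a ball. There exists $\alpha\in(0,1)$ such that, for all $\lambda\in(0,1)$, $a\geqslant0$ and $m\geqslant1$ integer, there exists $U\in C_c^\infty((a,a+m)\times B')$ with the following properties for $u=\ub+\nabla U$:
\begin{itemize}
\item[\rm(i)] $\|P_u(a+m,a)\mu\|\leqslant(1-\alpha/2)^{\lfloor m/2\rfloor}\|\mu\|$ if $\mu(\Ob)=0$;
\item[\rm(ii)] a particle starting in $D$ at time $a$ stays in $B''$ and lies in $D$ at time $a+m$ with probability at least $\lambda^m$.
\end{itemize}
\end{lem}

\pf{Lemma \ref{lem:well}}
Let $\alpha=c_1|D|/4\leqslant 1/4$ and $0<\eps\leqslant\alpha/2$. We construct $U$ on each interval $(s,s+1)$, $s=a,\dots,a+m-1$. Consider the scheme in $(s,s+1)\times B'$, with drift $\ub$, which sends all the particles present in $B'$ at time $s+\delta$ to the point $(s+1-\delta,x_B)$. Let $Q$ be its operator and $\nu=P(s+1,s+1-\delta)\delta_{x_B}$. For small $\delta$, we have $\nu(D)\geqslant1-\eps$, and a particle starting in $D$ is removed with probability at least $1-\eps$. For any starting point $x$, if $X$ is the uncontrolled diffusion,
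\[
Q\delta_x(D)\geqslant(1-\eps)\,\mathbb P(X_{s+\delta}\in B')+\mathbb P(X_{s+\delta}\notin B',\,X_{s+1}\in D)\geqslant(1-\eps)\,\mathbb P(X_{s+1}\in D)\geqslant3\alpha.
\]
Proposition \ref{traps} gives a potential whose solution operator $M_s$ on $(s,s+1)$ is within $\eps$ of $Q$. Thus
\begin{equation}\label{cycle}
M_s\delta_x(D)\geqslant\alpha\quad(x\in\Ob),\qquad\|M_s\delta_x-\nu\|\leqslant3\eps\leqslant\tfrac12\quad(x\in D).
\end{equation}
It follows that $\|M_{s+1}M_s(\delta_x-\delta_{x'})\|\leqslant2(1-\alpha)+\alpha$ for all $x,x'\in\Ob$. Hence $M_{s+1}M_s$ contracts measures of zero mass by the factor $1-\alpha/2$, which gives (i).

A particle located on $\partial B''$ stays within distance $\rho/2$ of its position for one unit of time with probability at least $\beta\in(0,1)$. The number $\beta$ depends only on $B$ and $\ub$, since $U$ vanishes in this region. By \eqref{cycle}, a particle starting in $D$ at time $s$ is outside $D$ at time $s+1$ with probability at most $4\eps$. By the strong Markov property, it therefore reaches $\partial B''$ before $s+1$ with probability at most $4\eps/\beta$. Choosing $\eps$ such that $1-8\eps/\beta\geqslant\lambda$ gives (ii).
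\cqfd

\begin{prop}\label{approx}
Let $B$ be a ball. There exists $T_0=T_0(\Omega,\ub,B)\geqslant1$ such that, for all $a\geqslant0$, $b\geqslant a+T_0$ and every trajectory $\yb$, the operator $\Pi_{\yb(b)}$ is a norm limit of operators $P_{\ub+\nabla V}(b,a)$ with $V\in C_c^\infty((a,b)\times B)$.
\end{prop}

\pf{Proposition \ref{approx}}
Let $\eps>0$. The lengths of the time intervals chosen below do not depend on $\eps$, $a$ or $\yb$.

\step{1: all data are brought close to the same law.}
Fix $\lambda\in(0,1)$ with $\lambda^2>1-\alpha/2$. For an even integer $m$, let $U$ be given by Lemma \ref{lem:well} on $(a+2,a+2+m)$, and let $u=\ub+\nabla U$. Set $I=(a,a+1)$, $J=(a+m+3,a+m+4)$ and $M=P_u(a+m+3,a+1)$. Lemma \ref{lem:well}(ii) and the lower bound on $p^B$, used before $a+2$ and after $a+2+m$, show that $q\geqslant c\lambda^m$ in \eqref{defq}, with $c$ independent of $m$. By Lemma \ref{lem:well}(i), the operator $E=\Pi_{M\delta_{x_B}}-M$, which takes its values in $L^1_0$, satisfies $\|E\|\leqslant2(1-\alpha/2)^{m/2}$.

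Since $\kappa$ does not depend on $m$, we can fix $m$ such that $2(1-\alpha/2)^{m/2}\leqslant\kappa c\lambda^m$. Set $a'=a+m+4$. Proposition \ref{key} gives $\nu\in\mathcal P$ and $V_1\in C_c^\infty((a,a')\times B)$, in which we include $U$, such that
\[
\|P_{\ub+\nabla V_1}(a',a)-\Pi_\nu\|\leqslant\eps.
\]

\step{2: this law is brought close to the trajectory.}
Let $\nu(t)=P(t,a')\nu$ and $a''=a'+l$, where $l$ is an integer. We apply Proposition \ref{key} with $u=\ub$, $I=(a'',a''+1)$, $J=(a''+2,a''+3)$ and
\[
Ez=\Big(\int_\Omega z\Big)\big(\yb(a''+2)-\nu(a''+2)\big).
\]
Here $\kappa q$ is bounded from below independently of $l$, while $\|E\|\leqslant2\vartheta^l$ by \eqref{doeblin}. We fix $l$ large enough. We obtain $V_2\in C_c^\infty((a'',a''+3)\times B)$ which sends $\nu(a'')$ within $\eps$ of $\yb(a''+3)$. Solution operators have norm $1$. Hence, with $V=V_1+V_2$ and $T_0=m+l+7$, we have $\|P_{\ub+\nabla V}(b,a)-\Pi_{\yb(b)}\|\leqslant2\eps$ for all $b\geqslant a+T_0$.
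\cqfd

We now fix three balls with disjoint closures contained in $\omega$. Whatever $x_0$ is, two of these closures do not contain it. We denote by $T_0$ the largest of the three times given by Proposition \ref{approx}, and we set $T^*:=T_0+2$.

\medskip
\pf{Theorem \ref{th:smooth}}
The first statement follows from Proposition \ref{approx}. For the second one, take $T=T^*$ and $\eps=e^{-\Lambda T^*}$, and extend $V$ periodically. Each period contracts measures of zero mass by the factor $\eps$, and $\eps^{\lfloor t/T^*\rfloor}\leqslant e^{-\Lambda(t-T^*)}$.
\cqfd

\subsection{From approximate to exact controllability}

We remove the error by infinitely many corrections. Each of them begins to observe before all the previous ones, acts after them, and stores its particles in a new ball.

\begin{prop}\label{exact}
Let $0<a_0<b_0<T$, $x_0\in\omega$, and let $F$ be a compact subset of $\omega\setminus\{x_0\}$. Let $S$ be a norm limit of operators $P_{\ub+\nabla V_0}(b_0,a_0)$, with $V_0$ smooth and compactly supported in $(a_0,b_0)\times F$. Then there exists $V\in\mathcal V_T(x_0)$ such that, on measures which do not charge $x_0$,
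\[
P_{\ub+\nabla V}(T,0)=P(T,b_0)\,S\,P(a_0,0).
\]
\end{prop}

\pf{Proposition \ref{exact}}

\step{1: choice of the parameters.}
Take strictly monotone sequences $a_k\downarrow0$ and $b_k\uparrow T$, with steps at most $1$. Take $R_1>0$ with $\overline B(x_0,R_1)\subset\omega\setminus F$. By Lemma \ref{lem:polar} with $\gamma\equiv x_0$, we choose inductively $0<R_{k+1}<R_k/2$ with the following property.
\begin{itemize}
\item[$(*)$] Any diffusion whose drift is smooth and equals $\ub$ on $B(x_0,R_k/2)$, and which starts outside this ball, reaches $\overline B(x_0,R_{k+1})$ by time $T$ with probability at most $2^{-k}$.
\end{itemize}
For $k\geqslant1$, let $B_k$ be a ball contained in $\{R_k/2<|x-x_0|<R_k\}$. Let $\kappa_k$ and $q_k$ be the constants of Proposition \ref{key} for the ball $B_k$, the intervals $I_k=(a_k,a_{k-1})$ and $J_k=(b_{k-1},b_k)$, and the drift $\ub$. Set $S_0=S$ and
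\[
\eta_k=\min(2^{-k},\kappa_kq_k),\qquad S_k=P(b_k,b_0)\,S\,P(a_0,a_k).
\]
All these objects are fixed before any potential is chosen.

\step{2: the corrections.}
We construct $V_0$ as in the statement, and $V_k\in C_c^\infty((a_k,b_k)\times B_k)$ for $k\geqslant1$, such that $u_k=\ub+\nabla(V_0+\dots+V_k)$ satisfies
\begin{equation}\label{induc}
\|P_{u_k}(b_k,a_k)-S_k\|\leqslant\eta_{k+1}.
\end{equation}
For $k=0$, this is possible by assumption. Suppose that \eqref{induc} holds at rank $k-1$. The drift $u_{k-1}$ equals $\ub$ for $t\in I_k\cup J_k$. It also equals $\ub$ on $B_k$ at all times, so that its constant \eqref{defq} is exactly $q_k$. The operator
\[
E=S_{k-1}-P_{u_{k-1}}(b_{k-1},a_{k-1})
\]
takes its values in $L^1_0$, since both terms take their values in $L^1(\Omega)$ and preserve mass. Moreover, $\|E\|\leqslant\eta_k\leqslant\kappa_kq_k$. As $S_k=P(b_k,b_{k-1})S_{k-1}P(a_{k-1},a_k)$, Proposition \ref{key} with $u=u_{k-1}$ gives $V_k$.

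\step{3: passage to the limit.}
Let $V=\sum_kV_k$ and $u=\ub+\nabla V$. The sum is locally finite in $[0,T]\times(\Ob\setminus\{x_0\})$, and $u=u_k$ outside $B(x_0,R_{k+1})$. Let $x\neq x_0$, and let $k$ be so large that $|x-x_0|\geqslant R_k/2$. Started from $x$ at any time, the diffusions with drifts $u$ and $u_k$ coincide until they reach $\overline B(x_0,R_{k+1})$. By $(*)$ applied to $u_k$, this happens by time $T$ with probability at most $2^{-k}$. Letting $k\to\infty$, we get $V\in\mathcal V_T(x_0)$. Together with \eqref{induc}, the same bound gives
\[
\|P_u(T,0)\delta_x-P(T,b_0)SP(a_0,0)\delta_x\|\leqslant2^{1-k}+\eta_{k+1}.
\]
We let $k\to\infty$ and integrate with respect to $x$.
\cqfd

\pf{Theorem \ref{th:exact}}
Among the three balls fixed above, let $B$ be one with $x_0\notin\overline B$. By Proposition \ref{approx}, we can apply Proposition \ref{exact} with $(a_0,b_0)=(1,T-1)$, $F=\overline B$ and $S=\Pi_{\yb(T-1)}$. The resulting solution operator is $\Pi_{\yb(T)}$.
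\cqfd

\pf{Theorem \ref{th:op}}
Let $B$ and $\widetilde B$ be two of the three balls whose closures do not contain $x_0$. Let $I=(a_0,t_0)$ with $a_0=\max(t_0/2,t_0-1)$. Suppose that we have found an interval $J=(b_1,b_0)$ of length at most $1$, with $t_0<b_1<b_0<T$, and a drift $u=\ub+\nabla U$, with $U\in C_c^\infty((t_0,b_1)\times(B\cup\widetilde B))$, such that
\begin{equation}\label{goal}
E:=P(b_1,t_0)K-P_u(b_1,t_0)\quad\mbox{satisfies}\quad\|E\|\leqslant\kappa q,
\end{equation}
where $\kappa$ and $q$ refer to the ball $B$. By Proposition \ref{key}, we can then apply Proposition \ref{exact} to $S=P(b_0,t_0)KP(t_0,a_0)$, and the theorem follows.

In case (ii), we fix any such $J$ and take $U=0$. Then \eqref{goal} holds as soon as $\eta\leqslant\kappa q$.

In case (i), take $J=(T-2,T-1)$, $m=\lfloor T-t_0-T_0-3\rfloor$, $\lambda=(1+\vartheta)/2$ and any trajectory $\yb$. On $(t_0+1,t_0+1+m)$, let $U$ be given by Lemma \ref{lem:well} in $B$. The interval $(t_0+1+m,b_1)$ has length between $T_0$ and $T_0+1$. On it, let $U$ be given by Proposition \ref{approx} in $\widetilde B$, with error at most $\vartheta^m$. Then $\|P_u(b_1,t_0)-\Pi_{\yb(b_1)}\|\leqslant\vartheta^m$. By \eqref{doeblin},
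\[
\|P(b_1,t_0)K-\Pi_{\yb(b_1)}\|=\|P(b_1,t_0)(K-\Pi_{\yb(t_0)})\|\leqslant\vartheta^m(\|K\|+1).
\]
Since $\|K\|\geqslant1$, we get $\|E\|\leqslant3\|K\|\vartheta^m$. The part of $U$ supported in $\widetilde B$ has no effect on $p_u^B$. Hence $q\geqslant c\lambda^m$ as before, with $c$ independent of $m$. As $\lambda>\vartheta$, \eqref{goal} holds for $T\geqslant C(1+\log\|K\|)$.
\cqfd

\pf{Corollary \ref{cor}}
Take $t_0=1$ in case (i) and $t_0=T/2$ in case (ii). The operator $P(t_0,0)$ is injective on $\mathcal M$, by Proposition \ref{neg1}(i) below and weak continuity at $t=0$. In both cases, the functions $z_i=P(t_0,0)y_i^0$ are thus linearly independent. Choose $\varphi_i\in L^\infty(\Omega)$ with $\int_\Omega\varphi_iz_j=\delta_{ij}$. In case (ii), the $\varphi_i$ can be kept bounded as the $y_i^0$ tend to the $\yb_i^0$. We apply Theorem \ref{th:op} to
\[
Kz=z+\sum_{i=1}^N\Big(\int_\Omega\varphi_iz\Big)\big(\yb_i(t_0)-z_i\big),
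\]
which preserves mass and sends $z_i$ to $\yb_i(t_0)$.
\cqfd

\section{Examples of non-controllability}\label{s:neg}

We first show that a singularity, a waiting time and the condition $d\geqslant2$ are all necessary. The waiting time is due to positivity, as for the heat equation with state constraints \cite{LTZ}.

\begin{prop}\label{neg1}
\begin{itemize}
\item[\rm(i)] If $u\in L^\infty(Q_T)^d$, then $P_u(T,0)$ is injective on $L^2(\Omega)$.
\item[\rm(ii)] Assume that $\Omega\setminus\overline\omega\ne\emptyset$. There exist $y_1^0,y_2^0\in\mathcal P$ and $T_1>0$ such that $\|y_1(T)-y_2(T)\|\geqslant1$ for all $T\leqslant T_1$, whatever the controls supported in $\omega$ applied to each of them.
\item[\rm(iii)] Assume that $\Omega=(0,1)$ and $\Omega\setminus\overline\omega\ne\emptyset$. There exist $y_1^0,y_2^0\in\mathcal P$ and, for every $T>0$, a constant $c(T)>0$ such that $\|y_1(T)-y_2(T)\|\geqslant c(T)$ for every common smooth control supported in $\omega$.
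\end{itemize}
\end{prop}

\pf{Proposition \ref{neg1}}
(i) Let $\mathcal A=1-\Delta$ with Neumann conditions. It is self-adjoint on $\mathcal H=H^1(\Omega)'$, with domain $H^1(\Omega)$ and form domain $L^2(\Omega)$. A solution belongs to $L^2(0,T;H^1(\Omega))\cap H^1(0,T;\mathcal H)$ and satisfies $\|\partial_ty+\mathcal Ay\|_{\mathcal H}\leqslant C\|\mathcal A^{1/2}y\|_{\mathcal H}$. By the backward uniqueness theorem of \cite{BT}, such a function vanishes identically if $y(T)=0$.

(ii) Take two disjoint balls in $\Omega\setminus\overline\omega$, and the Dirac masses at their centers. Up to a time $T_1$ independent of the controls, each particle stays in its own ball with probability at least $3/4$.

(iii) Let $O$ be an open interval with $\overline O\subset\Omega\setminus\overline\omega$. Let $y_1^0$ and $y_2^0$ be Dirac masses to the left and to the right of $\overline O$. The function $F(t,x)=\int_0^x(y_1-y_2)(t)$ solves $\partial_tF=\partial_x^2F+u\,\partial_xF$ and vanishes at $x=0$ and $x=1$. Initially, it is nonnegative and equals $1$ on $O$. By the maximum principle, $F\geqslant0$, and $F\geqslant F_O$ on $O$, where $F_O$ solves the Dirichlet problem in $O$ with drift $\ub$ and initial datum $1$. Hence $\|y_1(T)-y_2(T)\|\geqslant\max F_O(T,\cdot)>0$.
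\cqfd

Theorem \ref{th:exact} also fails for $d=1$, since the particle would remain on one side of $x_0$.

Finally, the two most usual ways of accelerating a diffusion give only bounded rates when they are localized, in contrast with Theorem \ref{th:smooth}.

\begin{prop}\label{neg2}
Let $\ub=0$ and $d\geqslant2$. Consider one of the following classes of drifts:
\begin{itemize}
\item[\rm(i)] $u=\nabla V(x)$ with $V\in C_c^\infty(\omega)$, where $\Omega\setminus\overline\omega\neq\emptyset$;
\item[\rm(ii)] $u(t,x)$ smooth, divergence-free and supported in $\omega=B(x_0,r)$, where $x_0\in\Omega$ and $r$ is small enough.
\end{itemize}
There exists $\Lambda_0$ such that, for every drift of the class, some solution $z$ of zero mean satisfies $\|z(t)\|\geqslant ce^{-\Lambda_0t}$ for all $t\geqslant0$, with $c>0$.
\end{prop}

\pf{Proposition \ref{neg2}}
(i) The generator is associated with the form $\int_\Omega|\nabla\psi|^2e^{-V}$ on $L^2(e^{-V}dx)$. Let $O$ be a ball disjoint from $\omega$. By the min-max principle, the first positive eigenvalue is at most the second Dirichlet eigenvalue $\Lambda_0$ of $O$. We take $z(0)=e^{-V}\psi$, where $\psi$ is an associated eigenfunction.

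(ii) Let $\lambda_1<\lambda_2$ be the two smallest distinct positive Neumann eigenvalues, and let $(\phi_i)$ be an orthonormal basis of the eigenspace of $\lambda_1$. Let $\eps>0$. Points have zero capacity, so that for small $r$ there exist functions $\widetilde\phi_i$ vanishing on $\omega$ with $\|\widetilde\phi_i-\phi_i\|_{H^1}\leqslant\eps$. Take $z(0)=\phi_1$. We have
\[
\frac d{dt}\langle z,\widetilde\phi_i\rangle=-\langle\nabla z,\nabla\widetilde\phi_i\rangle,\qquad\frac d{dt}\|z\|_{L^2}^2=-2\|\nabla z\|_{L^2}^2.
\]
Set $\mathcal N=2\sum_i\langle z,\widetilde\phi_i\rangle^2-\|z\|^2_{L^2}$, and write $z=z_1+z_2$, where $z_1$ is the projection of $z$ on the eigenspace of $\lambda_1$. Since $\|\nabla z_1\|_{L^2}^2=\lambda_1\|z_1\|^2_{L^2}$ and $\|\nabla z_2\|_{L^2}^2\geqslant\lambda_2\|z_2\|^2_{L^2}$,
\[
\mathcal N'+(\lambda_1+\lambda_2)\mathcal N\geqslant(\lambda_2-\lambda_1)\|z_1\|^2_{L^2}+2\|\nabla z_2\|_{L^2}^2-(\lambda_1+\lambda_2)\|z_2\|_{L^2}^2-C\eps\|\nabla z\|_{L^2}^2\geqslant0
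\]
if $\eps$ is small, depending only on $\Omega$. For such $\eps$, we also have $\mathcal N(0)\geqslant1/2$ and, by the maximum principle, $\mathcal N\leqslant2\|z\|_{L^2}^2\leqslant2\|\phi_1\|_{L^\infty}\|z\|$. The result follows with $\Lambda_0=\lambda_1+\lambda_2$.
\cqfd

\end{document}
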